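\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proofof}[1]{\medbreak\noindent{\bf Proof of #1.} }{\qed\medbreak}

\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\eps}{\epsilon}
\newcommand{\op}{{\rm op}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\calZ}{\mathcal{Z}}

\title{The free Ising gradient need not be a factor of iid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given the FK-Ising configuration on a Cayley graph, the free Loop $O(1)$ model is a uniform element of a cycle space, and the gradient of the free Ising model is a uniform element of a cut space. Is the gradient always a factor of iid? We answer this question of Hutchcroft and of Angel, Ray and Spinka in the negative. Every finitely generated acylindrically hyperbolic group, nonabelian free groups included, has a Cayley graph where, for an interval of temperatures, the gradient is not even a weak limit of factors of iid. For infinite hyperbolic groups with property (T) this happens on every Cayley graph, and we determine the interval exactly. We also give new ranges of parameters in which the free Loop $O(1)$ model is a factor of iid.
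\end{abstract}

\section{Introduction}

The edge sets of a finite graph $G$ form a vector space over the two-element field, in which the cycle space and the cut space are orthogonal complements. The Ising model puts a measure on both. Let $\omega$ be the FK-Ising configuration. A uniform element of the cycle space of $\omega$ is a sample of the {\it Loop $O(1)$ model}. A uniform cut of $G$ among those disjoint from $\omega$ is a sample of the {\it gradient} of the Ising model, that is, of the set of edges whose endpoints have different spins.

On an infinite graph both models have a free and a wired version. Which of them are factors of iid? The question comes from Hutchcroft's proof that the Ising phase transition is continuous on nonamenable groups \cite{H}. The wired gradient is a factor of iid because the plus state is \cite{HJL}, and the wired Loop $O(1)$ model was settled for unimodular graphs by Angel, Ray and Spinka \cite{ARS}. For the free Loop $O(1)$ model, their approach is to find a locally finite generating set of the cycle space of $\omega$ and to toss a coin for each generator. Tim\'ar \cite{T} carried this out for finitely presented groups at low temperature.

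For the free gradient a locally finite generating set is always available: the boundaries of the clusters of $\omega$. Here the difficulty is to toss a coin for an infinite generator. In the cases understood so far, this can be circumvented. On amenable Cayley graphs there is at most one infinite cluster, and it needs no coin. On trees the gradient is iid. On unimodular planar maps with a locally finite dual it is a factor of iid at every temperature \cite{ARS}. Moreover, on every Cayley graph it passes the spectral radius test, which is the standard way of showing that the free spins are {\it not} a factor of iid \cite[Theorem 5.5]{H}. This led to the question whether the free gradient is always a factor of iid, see \cite[Section 5.4]{H} and \cite[Section 1]{ARS}. We show that it is not.

\begin{theorem}\label{acyl}
Let $\Gamma$ be a finitely generated acylindrically hyperbolic group. There is a $\beta_1>0$ with the following property. For every $\beta_0\in(0,\beta_1)$, the group $\Gamma$ has a Cayley graph on which the gradient of the free Ising model is not a weak limit of factors of iid for any $\beta\in[\beta_0,\beta_1]$.
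\end{theorem}

This class contains all nonelementary hyperbolic groups. For free groups and surface groups, the results quoted above therefore depend on the choice of generators. For other groups no choice of generators helps. Let $\tau_\beta(u,v)$ be the two-point function of the free Ising model and $T_\beta$ the matrix with these entries. Write $\beta_c$ for the usual critical point, and set
$$\beta_2=\sup\{\beta: T_\beta\text{ is bounded on }\ell^2\},\qquad \beta_u=\sup\{\beta:\inf\nolimits_{u,v}\tau_\beta(u,v)=0\}.$$

\begin{theorem}\label{kazhdan}
On every Cayley graph of a nonelementary hyperbolic group, $\beta_c<\beta_2<\beta_u$. If the group also has property (T), then $\beta_u<\infty$, and the free gradient fails to be a weak limit of factors of iid if and only if $\beta_2<\beta\leq\beta_u$.
\end{theorem}

Cocompact lattices in ${\rm Sp}(n,1)$, $n\geq2$, are examples. As the temperature decreases, the gradient first stops being a factor of iid and later becomes one again. The positive half of this statement holds in general, and it also holds for the Loop $O(1)$ model.

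\begin{theorem}\label{positive}
On any infinite Cayley graph, if $\beta<\beta_2$ or $\beta>\beta_u$, then the free gradient and the free Loop $O(1)$ model of parameter $x=\tanh\beta$ are factors of iid.
\end{theorem}

\begin{remark}
Theorem 4 of \cite{T} treats $x$ close to 1. Theorem \ref{positive} covers every $\beta>\beta_u$, and on hyperbolic groups also an interval above $\beta_c$, where $\omega$ has infinitely many infinite clusters. We do not settle the Loop $O(1)$ model for $\beta\in[\beta_2,\beta_u]$. At $\beta_2$ we only show that the gradient is a weak limit of factors of iid.
\end{remark}

Both negative results use the same principle. Resample the labels gradually, and compare the output of a factor with its original value. The density of the disagreements varies continuously, but we show that a certain small value is forbidden. This is the idea behind Popa's cocycle superrigidity \cite{P,PS} and the overlap gap method \cite{GS}, and Bowen \cite{Bo} used a related obstruction for parity check codes. In Theorem \ref{acyl} the gap comes from parity checks imposed by a strongly coupled subgroup, and in Theorem \ref{kazhdan} it comes from property (T). Our study of the two-point function borrows from Gou\"ezel's work on Green functions \cite{Go}. The percolation analogue of $\beta_c<\beta_2$ was proved in \cite{H2} for hyperbolic graphs and in \cite{O2} in general. The spin construction in Theorem \ref{positive} adapts the method of Nam, Sly and Zhang \cite{NSZ}, which gave the exact threshold for the spins on regular trees in \cite{O1}.

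Section \ref{definitions} collects definitions and tools, and Theorem \ref{acyl} is proved in Section \ref{checks}. Sections \ref{twopoint} and \ref{rigid} contain the proof of Theorem \ref{kazhdan}. It uses Theorem \ref{positive}, which is proved independently in Section \ref{constructions}.

\section{Definitions, preliminaries}\label{definitions}

Let $G$ be the right Cayley graph of an infinite group $\Gamma$ with a finite symmetric generating set $S$. The identity is $o$, the graph distance is $d$, and $|g|=d(o,g)$. Let $(Z_k)$ be the lazy simple random walk from $o$. For a finitely supported $f:\Gamma\to\mathbb R$, let $\|f\|_\op$ be the norm of the matrix $f(u^{-1}v)$ on $\ell^2(\Gamma)$.

A process is a {\it factor of iid} if it is distributed as a measurable $\Gamma$-equivariant function of iid labels $\xi=(\xi_v)_{v\in\Gamma}$. Our negative results thus also exclude factors that commute with all automorphisms of $G$. The representation of $\Gamma$ on the square integrable functions of $\xi$ with mean zero embeds in a multiple of the regular representation \cite{KT}. Hence every square integrable factor $(Y_v)$ satisfies
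\begin{equation}\label{spectral}
\Bigl|\sum_g f(g)\Cov(Y_o,Y_g)\Bigr|\leq\|f\|_\op\Var(Y_o).
\end{equation}
Let $\xi'$ be an independent copy of $\xi$, and let $U=(U_v)$ be independent uniform variables in $[0,1]$. Put $\xi^t_v=\xi'_v$ if $U_v\leq t$, and $\xi^t_v=\xi_v$ otherwise. Every measurable function of $\xi^t$ is continuous in probability in $t$. This is clear for functions of finitely many labels, and follows in general because the law of $\xi^t$ does not depend on $t$.

The {\it Ising model} on a finite subgraph $\Lambda$ gives $\sigma\in\{\pm1\}^{V(\Lambda)}$ weight $\exp(\beta\sum_{uv\in E(\Lambda)}\sigma_u\sigma_v)$. Write $\tau_\Lambda(u,v)$ for the mean of $\sigma_u\sigma_v$. By the Griffiths inequalities, all correlations increase with $\Lambda$ and $\beta$. So the {\it free Ising measure}, the limit as $\Lambda\uparrow G$, exists and is left continuous in $\beta$. Its two-point function $\tau(u,v)=\tau(u^{-1}v)$ satisfies
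\begin{equation}\label{griffiths}
\tau(gh)\geq\tau(g)\tau(h),\qquad \tau(g)\geq(\tanh\beta)^{|g|}.
\end{equation}
It is summable for $\beta<\beta_c$ \cite{DT}. The {\it gradient} of $\sigma$ is the edge labelling $\nabla\sigma(uv)=\sigma_u\sigma_v$. The {\it free Loop $O(1)$ model} is the limit of the measures that give an even subgraph $\eta$ of $\Lambda$ weight $x^{|\eta|}$.

Let $\phi$ be the free FK-Ising measure with $p=1-e^{-2\beta}$, see \cite{Gr}. Independent fair signs on its clusters give the free Ising measure, so $\tau(u,v)=\phi(u\leftrightarrow v)$. The measure $\phi$ is insertion and deletion tolerant, is dominated by Bernoulli($p$) percolation, and is a factor of iid \cite{HJL}.

\begin{lemma}\label{lro}
The following are equivalent: (i) $\inf\tau>0$; (ii) $\lim_k\E\tau(Z_k)>0$; (iii) $\phi$ has exactly one infinite cluster almost surely.
\end{lemma}

\begin{proof}
The limit in (ii) exists by the spectral theorem, and it is the expected frequency of visits of the walk to the cluster of $o$. By \cite[Sections 3 and 4]{LS}, all infinite clusters have the same frequency. If it is positive then there are finitely many of them, hence one by insertion tolerance. The FKG inequality gives (iii)$\Rightarrow$(i), and (i)$\Rightarrow$(ii) is clear.
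\end{proof}

\begin{lemma}\label{power}
If $0<\beta'<\beta$, then $\tau_{\beta'}\leq\tau_\beta^{1+c}$ for some $c>0$.
\end{lemma}

\begin{proof}
Work on a finite connected graph with ordered edges, and let $A=\{u\leftrightarrow v\}$. Let $r_e$ be the conditional probability that $e$ is open given the earlier edges, and $r'_e$ the same given also $A$. Then $r_e\in[\frac{p}{2-p},p]$ is an increasing function of $\omega$, and $r_e'\geq r_e$. The relative entropy of Bernoulli($r'_e$) with respect to Bernoulli($r_e$) is at most $(r'_e-r_e)/(r_e(1-r_e))$. By the chain rule for relative entropy and FKG,
$$-\log\phi(A)\leq C\sum_e\phi(r'_e-r_e\,|\,A)\leq C\sum_e\bigl(\phi(\omega_e\,|\,A)-\phi(\omega_e)\bigr)=Cp(1-p)\frac{d}{dp}\log\phi(A).$$
Here $C$ depends only on $\beta'$ and $\beta$ for $p$ in the corresponding interval. Integrate, and pass to the limit.
\end{proof}

We will use {\it random currents} \cite{A}. A current ${\bf n}:E(\Lambda)\to\mathbb N$ has weight $\prod_e\beta^{{\bf n}_e}/{\bf n}_e!$, and its sources are the vertices of odd total degree. Let $\Prob^{uv}$ be the resulting probability measure on currents with source set $\{u\}\triangle\{v\}$. The odd edges form a subgraph $\eta$ with weight $(\tanh\beta)^{|\eta|}$. Given $\eta$, the other edges are nonzero independently with probability $1-1/\cosh\beta$. Two superscripts denote two independent currents, and then $\leftrightarrow$ refers to the support of their sum. The switching lemma gives
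\begin{gather}
\Prob^{\emptyset,\emptyset}(v\leftrightarrow w)=\tau_\Lambda(v,w)^2,\qquad
\tau_\Lambda(v,w)\Prob^{vw,\emptyset}(v\leftrightarrow z)=\tau_\Lambda(v,z)\tau_\Lambda(z,w),\label{switch}\\
\frac{\partial}{\partial\beta}\tau_\Lambda(y,z)=\sum_{(u,v):\,uv\in E(\Lambda)}\tau_\Lambda(y,u)\tau_\Lambda(z,v)\Prob^{yu,zv}(y\not\leftrightarrow z).\label{derivative}
\end{gather}
The {\it backbone} is the following path from $u$ to $v$ in $\eta$. At the current vertex, inspect the uninspected edges in a fixed order until one of them is in $\eta$, and cross that edge. Stop on reaching $v$. It satisfies the chain rule \cite{A,AF}
\begin{equation}\label{chain}
\tau_\Lambda(u,v)\Prob^{uv}(\text{the backbone visits }z_1,\ldots,z_k\text{ in this order})\leq\prod_{j=0}^k\tau_\Lambda(z_j,z_{j+1}),
\end{equation}
where $z_0=u$ and $z_{k+1}=v$. To see this, stop at the first visit to $z_1$. The part already traced is a backbone from $u$ to $z_1$, and the rest is a backbone in the graph of uninspected edges. Apply induction in that graph, and then monotonicity in $\Lambda$.

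\section{Parity checks from a subgroup}\label{checks}

Let $F$ be the free group on $a,b$. If $\zeta$ labels the edges of its Cayley tree by $\pm1$, let $\zeta[g]$ be the product of the labels on the geodesic from $o$ to $g$. A subgroup $H$ is {\it malnormal} if $H\cap gHg^{-1}$ is trivial for all $g\notin H$.

\begin{lemma}\label{subgroup}
There are a finite set $A\subset F$ and an $\eps_0>0$ such that
\begin{itemize}
\item[(i)] $H=\langle A\rangle$ is malnormal and $a\notin H$;
\item[(ii)] if $\zeta$ is a factor of iid with $\Prob(\zeta[h]=-1)<\eps_0$ for all $h\in A$, then $|\E\zeta[a]|\geq3/4$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $l$ be large and $N=l^5$. For $s\in\{a,b\}$ and $1\leq i\leq N$ choose words $w_{s,i},p_{s,i},q_{s,i}$ of length $10l$ in the positive letters $a,b$, and call them {\it blocks}. We require that $w_{s,i}$ does not begin with $s$, and that the subwords of length $l$, at all positions of all blocks, are distinct. If the unprescribed letters are chosen uniformly, the second requirement fails with probability at most $(60lN)^22^{1-l}<1$. Let $A$ consist of the $4N$ words
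$$w_{s,i}\,p_{s,i}\qquad\text{and}\qquad s^{-1}w_{s,i}\,q_{s,i}.$$

(i) If $h,h'\in A\cup A^{-1}$ and $h'\neq h^{-1}$, fewer than $l$ letters of any block cancel in $hh'$. So the geodesic of a reduced product of such elements consists of {\it pieces}, which are the remains of the blocks, separated by gaps of at most two edges. Each piece has length at least $8l$. In particular $a\notin H$. Each piece lies on a full copy of its block in the tree, and for a $p$- or $q$-block this copy ends at an element of $H$.

Suppose that $o\neq h\in H\cap gHg^{-1}$. Then the axis of $h$ is divided into pieces in two ways. The copies of $p$- and $q$-blocks end in $H$ in the first division and in $gH$ in the second. A $p$- or $q$-piece of the first shares at least $l$ consecutive edges with some piece of the second. Reading these edges in their positive direction determines the block and the position in it. So the two copies coincide, and their endpoint lies in $H\cap gH$. Thus $g\in H$.

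(ii) For a factor of iid $\zeta$, let $D$ be the set of vertices $v$ such that $\{v,va\}$ or $\{v,vb\}$ has label $-1$. Put
$$\delta(\zeta)=\Prob(o\in D),\qquad \eps(\zeta)=\max_{h\in A}\Prob(\zeta[h]=-1).$$
Let $Q_{s,i}$ consist of the words $w_{s,i}r$, where $r$ is a proper, possibly empty, prefix of $p_{s,i}$ or $q_{s,i}$. These sets are disjoint. Their union $Q$ has at most $4N$ elements of each length in $[10l,20l)$, and no others. Haagerup's inequality \cite{Ha} states that $\|f\|_\op\leq(k+1)\|f\|_2$ when $f$ is supported on words of length $k$. For large $l$ we get
$$|Q|\leq40lN,\qquad\|1_Q\|_\op\leq400l^2\sqrt N\leq N/2.$$
Outside an event of probability at most $4N\eps(\zeta)$, for all $s$ and $i$ the labels have product 1 both from $o$ to $w_{s,i}p_{s,i}$ and from $s$ to $w_{s,i}q_{s,i}$. If this holds and $\zeta[s]=-1$, then $\zeta[w_{s,i}p_{s,i}]\neq\zeta[w_{s,i}q_{s,i}]$, so $D$ meets $Q_{s,i}$ for each $i$. By \eqref{spectral},
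$$N\bigl(\delta(\zeta)-4N\eps(\zeta)\bigr)\leq\sum_{g\in Q}\Prob(o\in D,\ g\in D)\leq40lN\delta(\zeta)^2+\frac N2\delta(\zeta).$$
Set $\delta_0=1/(160l)$ and $\eps_0=\delta_0/(32N)$. The inequality shows that no factor of iid has both $\delta(\zeta)=\delta_0$ and $\eps(\zeta)<2\eps_0$.

Now let $\eps(\zeta)<\eps_0$, and consider the edgewise products $\zeta_t=\zeta(\xi)\zeta(\xi^t)$. They are factors of iid with $\eps(\zeta_t)<2\eps_0$. Since $\delta(\zeta_t)$ is continuous and vanishes at $t=0$, we have $\delta(\zeta_1)<\delta_0$. But $\zeta_1$ is the product of two independent copies of $\zeta$, so $1-(\E\zeta[a])^2\leq2\delta(\zeta_1)<2\delta_0$.
\end{proof}

We will couple the spins strongly along the cosets of $H$. Malnormality will ensure that different cosets remain weakly correlated. For this we need three facts about hyperbolically embedded subgroups.
\begin{itemize}
\item[(a)] An acylindrically hyperbolic group has a hyperbolically embedded subgroup isomorphic to $F\times K$, with $K$ finite (\cite{Os}, \cite[Theorem 2.24]{DGO}).
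\item[(b)] An almost malnormal quasiconvex subgroup of a hyperbolic group is hyperbolically embedded, and being hyperbolically embedded is transitive (\cite[Theorem 7.11]{B}, \cite[Propositions 4.28 and 4.35]{DGO}).
\item[(c)] Let $P$ be hyperbolically embedded in $\Gamma$ and let $S\subset\Gamma$ be finite. There are a finite $Y\subset P$ and a constant $C$ as follows. Suppose that $h_0s_1h_1\cdots s_nh_ns_{n+1}=o$ with $h_i\in P$ and $s_i\in S$, and that the $n+1$ cosets $h_0s_1\cdots h_{i-1}s_iP$, $0\leq i\leq n$, are distinct. Then the $h_i$ can be written as words in $Y$ of total length at most $C(n+1)$. This is the bound on isolated components of a cycle, \cite[Lemma 4.11, Theorem 4.24 and Corollary 4.27]{DGO}.
\end{itemize}

\begin{proofof}{Theorem \ref{acyl}}
Take $F\times K\leq\Gamma$ from (a) and $H\leq F$ from Lemma \ref{subgroup}. Finitely generated subgroups of $F$ are quasiconvex, so by (b) the group $P=H\times K$ is hyperbolically embedded in $\Gamma$. Note that $a\notin P$. Fix a finite symmetric generating set $S$ of $\Gamma$ containing $a$ and $b$. Let $G_R$ be the Cayley graph whose generators are $S$ and the nontrivial elements of $H$ of length at most $R$ in $F$.

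If $o$ and $a$ are connected in a percolation on $G_R$, then some $n\geq1$ distinct open $S$-edges form a self-avoiding path of cosets from $P$ to $aP$. Such a path is determined by a relation as in (c), with $s_{n+1}=a^{-1}$. So there are at most $C_1^n$ of these paths, where $C_1$ does not depend on $R$. By domination with Bernoulli percolation, there is a $\beta_1>0$ such that
\begin{equation}\label{weak}
0\leq\tau(a)\leq\sum_{n\geq1}C_1^n(1-e^{-2\beta})^n\leq\frac12\qquad\text{for all }R\text{ and all }\beta\leq\beta_1.
\end{equation}
On the other hand, for $h\in A$ the number $m$ of common neighbors of $o$ and $h$ in $G_R$ tends to infinity with $R$. Keeping only these paths of length two gives $\tau(h)\geq\tanh\bigl(m\,{\rm artanh}(\tanh^2\beta)\bigr)$. Given $\beta_0$, fix $R$ so that $\Prob(\sigma_o\neq\sigma_h)<\eps_0$ for all $h\in A$ and $\beta\geq\beta_0$.

Let $\beta\in[\beta_0,\beta_1]$, and suppose that factors of iid $\zeta_n$ on $G_R$ converge weakly to $\nabla\sigma$. Their restrictions to the Cayley tree of $F$ are factors of iid for $F$, where the label of $v\in F$ is $(\xi_{vr})_r$ and $r$ runs over representatives of the right cosets of $F$. For each $g\in F$ we have $\E\zeta_n[g]\to\tau(g)$. So Lemma \ref{subgroup} applies for large $n$ and gives $\tau(a)\geq3/4$. This contradicts \eqref{weak}.
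\end{proofof}

\section{The two-point function on hyperbolic groups}\label{twopoint}

In this section $\Gamma$ is nonelementary hyperbolic. Thus the Gromov product $(y|z)_m=\frac12(d(y,m)+d(z,m)-d(y,z))$ satisfies $(y|z)_m\geq\min\{(y|w)_m,(w|z)_m\}-\delta$ for a fixed $\delta$. For a function $f$ on $\Gamma$, let $f_n$ be its restriction to the sphere of radius $n$, and put $\|f\|_{[n]}=\|f_n\|_2$. We use three standard properties.

First, the Haagerup inequality for hyperbolic groups (see \cite[Section 4]{OR}) states that
\begin{equation}\label{haag}
\|f_k*f'_l\|_{[n]}\leq C\|f\|_{[k]}\|f'\|_{[l]},\qquad\text{and hence}\qquad\|f_k\|_\op\leq C(2k+1)\|f\|_{[k]}.
\end{equation}

Second, fix $\alpha>0$ with $e^{8\alpha\delta}\leq2$. For every vertex $m$ and every path $\gamma$ from $y$ to $y'$,
\begin{equation}\label{floyd}
e^{-4\alpha(y|y')_m}\leq C\sum_{z\in\gamma}e^{-4\alpha d(z,m)},
\end{equation}
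where each vertex is counted once. Indeed, $\varrho(y,y')=e^{-4\alpha(y|y')_m}$ satisfies $\varrho(z_0,z_k)\leq2\sum_j\varrho(z_{j-1},z_j)$. This follows by induction, splitting the chain at the step where half of the sum is reached. Apply it to the loop erasure of $\gamma$.

Third, there is an integer $C_0$ such that
\begin{equation}\label{connect}
\text{for all }g_1,g_2,h\in\Gamma\text{ there is }c\in\Gamma\text{ with }|c|,\ (g_1|ch)_o,\ (g_2|ch)_o\leq C_0.
\end{equation}
Otherwise, take a limit of counterexamples in $\Gamma\cup\partial\Gamma$. The limit of $h$ would be a boundary point with an orbit of size at most two, which is impossible in a nonelementary group.

For $R<\infty$ let $\tau^R_\beta(g)$ be the maximum of $\tau_B(o,g)$ over the balls $B$ of radius $R$ that contain $o$ and $g$, or 0 if there is none. Balls are viewed as induced subgraphs. The function $\tau^R_\beta$ has finite support, and it is continuous and nondecreasing in $\beta$. It is at most $\tau_\beta$, and tends to $\tau^\infty_\beta:=\tau_\beta$ as $R\to\infty$.

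\begin{lemma}\label{submult}
Let $f=\tau^R_\beta$ with $R\leq\infty$, and $\bar f(n)=\sup_ke^{-\alpha|k-n|}\|f\|_{[k]}$. Then $\bar f(n_1+n_2)\leq C_*\bar f(n_1)\bar f(n_2)$, where $C_*\geq1$ depends only on $G$.
\end{lemma}

\begin{proof}
If $m$ lies on a geodesic from $o$ to $g$, then \eqref{floyd} for the backbone and \eqref{chain} give
\begin{equation}\label{simon}
f(g)\leq C\sum_ze^{-4\alpha d(z,m)}f(z)f(z^{-1}g).
\end{equation}
Let $|g|=n_1+n_2$ and $|m|=n_1$. If $|z|=k$ and $|z^{-1}g|=l$, then $2d(z,m)\geq|k-n_1|+|l-n_2|$. By \eqref{haag},
$$\|f\|_{[n_1+n_2]}\leq C\sum_{k,l}e^{-2\alpha(|k-n_1|+|l-n_2|)}\|f\|_{[k]}\|f\|_{[l]}\leq C_*\bar f(n_1)\bar f(n_2).$$
Any $k\geq0$ can be written as $k_1+k_2$ with $k_i\geq0$ and $|k_1-n_1|+|k_2-n_2|=|k-n_1-n_2|$. Apply the last display to $k_1,k_2$, and use $\bar f(k_i)\leq e^{\alpha|k_i-n_i|}\bar f(n_i)$.
\end{proof}

\begin{lemma}\label{supermult}
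Let $\beta\geq\beta_0>0$.
\begin{itemize}
\item[(i)] Let $q\in\{1,2\}$. If $A(n)=\sum_{|g|=n}\tau(g)^q$ grows subexponentially, then it is bounded by a constant depending only on $G$ and $\beta_0$.
\item[(ii)] If $\|\tau\|_{[n]}$ is bounded, then $\tau(g)\to0$ as $|g|\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $|g|=n$ and $|h|=m$, take $c$ from \eqref{connect} with $g_1=g^{-1}$. The length of $gch$ is within $3C_0$ of $n+m$. Since $(g|gch)_o\geq n-C_0$, the product $gch$ determines $g$ up to bounded distance, so it has boundedly many preimages $(g,h)$. By \eqref{griffiths}, $\tau(g)\tau(h)\leq C\tau(gch)$ and $A(k+1)\leq CA(k)$. Hence $A(n)A(m)\leq C'A(n+m-3C_0)$ for $n,m\geq3C_0$. So $A(n+3C_0)/C'$ is supermultiplicative, and subexponential growth forces it to be at most 1.

(ii) Fix $\eps>0$. Suppose that $\tau(g)\geq\eps$, and let $o=m_0,\ldots,m_n=g$ be a geodesic. Apply \eqref{simon} with $m=m_i$. By Cauchy-Schwarz, the terms with $d(z,m_i)=j$ sum to at most $C(2j+1)e^{-4\alpha j}$. So $\tau(z)$ is bounded below at some $z$ within bounded distance of $m_i$. By \eqref{griffiths}, $\tau(m_i)\geq\eps'>0$, where $\eps'$ does not depend on $g$ or $i$.

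Take $c_i$ from \eqref{connect} with $g_1=m_i^{-1}$, $g_2=m_i^{-1}g$ and $h=m_{n-i}$, and put $h_i=m_ic_im_{n-i}$. Then $|h_i|$ is within $3C_0$ of $n$, and $d(g,h_i)$ is within $3C_0$ of $2(n-i)$. So at least $n/(3C_0+1)$ of the $h_i$ are distinct. They lie in boundedly many spheres, and $\tau(h_i)$ is bounded below by \eqref{griffiths}. Therefore $n$ is bounded.
\end{proof}

\begin{proposition}\label{threshold}
We have $\beta_c<\beta_2<\infty$, and $\|\tau_{\beta_2}\|_{[n]}$ is bounded. If $\|\tau_\beta\|_{[n]}$ grows subexponentially, then $\beta\leq\beta_2$.
\end{proposition}

\begin{proof}
First note that $T_\beta$ is bounded if $\|\tau_\beta\|_{[n]}\to0$. Indeed, then $\bar\tau_\beta(n)\to0$, the decay is exponential by Lemma \ref{submult}, and we can sum \eqref{haag} over the spheres.

Suppose that $\|\tau_\beta\|_{[n]}$ grows subexponentially. By Lemma \ref{supermult} it is bounded and $\tau_\beta\to0$. By Lemma \ref{power}, $\|\tau_{\beta'}\|_{[n]}\to0$ for every $\beta'<\beta$. So $\beta\leq\beta_2$.

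For $\beta<\beta_2$ we have $\tau_\beta\in\ell^2$. Since $\Gamma$ has exponential growth, \eqref{griffiths} gives $\beta_2<\infty$. Summability below $\beta_c$ gives $\beta_2\geq\beta_c>0$. Lemma \ref{supermult}(i) and left continuity show that $\|\tau_{\beta_2}\|_{[n]}$ is bounded.

In the same way, $\sum_{|g|=n}\tau_{\beta_c}(g)$ is bounded. With Lemma \ref{supermult}(ii) this gives $\|\tau_{\beta_c}\|_{[n]}\to0$, so $T_{\beta_c}$ is bounded. By \eqref{derivative}, the finite volume matrices satisfy $\|\partial_\beta T_\Lambda\|\leq|S|\,\|T_\Lambda\|^2$. Hence $1/\|T_\beta\|=\inf_\Lambda1/\|T_\Lambda\|$ is Lipschitz in $\beta$, and $\beta_c<\beta_2$.
\end{proof}

To go past $\beta_2$ we must exclude a jump of $\tau_\beta$. There the factor $\Prob(y\not\leftrightarrow z)$ in \eqref{derivative} is needed. It is exponentially small because two long backbones with nearby endpoints come close to each other many times.

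\begin{lemma}\label{lipschitz}
For every $M\geq1$ there are $\theta>0$ and constants $(C_g)_{g\in\Gamma}$ as follows. Let $\beta\geq\beta_2$ and $R<\infty$, and suppose that $f=\tau^R_\beta$ satisfies $\|f\|_{[n]}\leq Me^{\theta n}$ for all $n$. Then $\partial_\beta\tau_B(o,g)\leq C_g$ for every ball $B$ of radius $R$ containing $o$ and $g$.
\end{lemma}

\begin{proof}
We will choose $\theta\leq\alpha$ at the end. Fix geodesics $[u,v]=u[o,u^{-1}v]$. Call a path from $u$ to $v$ {\it wild} if more than a tenth of the vertices of $[u,v]$ are at distance greater than $\ell$ from it. We claim that for some $\ell$ depending only on $G$ and $M$, there is a function $w$ with
\begin{equation}\label{wild}
\tau_B(u,v)\Prob^{uv}(\text{the backbone is wild})\leq w(u^{-1}v),\qquad\|w\|_{[n]}\leq2Me^{-n}.
\end{equation}

By translation we may take $u=o$. Let $m_0,\ldots,m_n$ be the vertices of $[o,v]$. Fix an integer $L>2\delta+1$, and assume $\ell\geq L$. The function $\pi(z)=(z|v)_o$ is 1-Lipschitz, with $\pi(o)=0$ and $\pi(v)=n$, and
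$$(z|o)_{m_i}-(z|v)_{m_i}=i-\pi(z).$$
For a path $\gamma$ from $o$ to $v$ and $L\leq i\leq n-L$, let $\gamma_i$ be its segment from the first vertex $y$ with $\pi\geq i-L$ to the first vertex $y'$ with $\pi\geq i+L$. By the last identity, $(y|o)_{m_i}$ and $(y'|v)_{m_i}$ exceed $2\delta$. As $(o|v)_{m_i}=0$, hyperbolicity forces $(y|y')_{m_i}\leq2\delta$. So \eqref{floyd} gives
\begin{equation}\label{segment}
1\leq C\sum_{z\in\gamma_i}e^{-4\alpha d(z,m_i)}.
\end{equation}
Let $k=\lceil n/(20L)\rceil$. If $\gamma$ is wild, there are $i_1<\dots<i_k$, at least $2L$ apart, such that each $m_{i_j}$ is at distance greater than $\ell$ from $\gamma$. These indices lie in $[L,n-L]$, and the segments $\gamma_{i_j}$ occur in order. Multiplying the inequalities \eqref{segment} and using \eqref{chain}, we see that the first part of \eqref{wild} holds with
$$w(v)=C^k\sum_{i_1<\dots<i_k}\ \sum_{d_1,\ldots,d_k>\ell}e^{-4\alpha\sum_jd_j}\sum_{z_j:\,d(z_j,m_{i_j})=d_j}\ \prod_{j=0}^kf(z_j^{-1}z_{j+1}),$$
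where $z_0=o$ and $z_{k+1}=v$.

Fix $(i_j)$ and $(d_j)$, and put $i_0=d_0=d_{k+1}=0$ and $i_{k+1}=n$. Split the inner sum according to the values of $r_j=|z_j|$ and $s_j=d(z_j,z_{j+1})$. We have $|r_j-i_j|\leq d_j$ and $|s_j-(i_{j+1}-i_j)|\leq d_j+d_{j+1}$, so there are at most $\prod_j(2d_j+1)^3$ choices. For each choice the sum is at most the iterated convolution of $f_{s_0},\ldots,f_{s_k}$, restricted to one sphere after each step. By \eqref{haag}, this has norm at most $C^kM^{k+1}e^{\alpha(n+2\sum_jd_j)}$. Therefore
$$\|w\|_{[n]}\leq2^{n+1}Me^{\alpha n}\Bigl(CM\sum_{j>\ell}(2j+1)^3e^{-2\alpha j}\Bigr)^k.$$
Since $k\geq n/(20L)$, a large $\ell$ gives \eqref{wild}.

Now consider the term $(u,v)$ of \eqref{derivative} for $\tau_B(o,g)$, where $n=|u|$ is large in terms of $|g|$. For $i<n-|g|$, the $i$th vertices of $[o,u]$ and $[g,v]$, counted from $u$ and $v$, are within $4\delta+3$ of each other. So if neither backbone is wild, at least $n/2$ vertices of $[o,u]$ are within $\ell+4\delta+3$ of both backbones.

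Two vertices of $B$ at bounded distance are joined by a path of bounded length inside $B$, uniformly in $R$. To find it, move both a large bounded number of steps towards the center. They stay at bounded distance by hyperbolicity, and can then be joined by a geodesic within $B$, or else through the center. Hence there are at least $cn$ edge-disjoint paths of bounded length in $B$ joining the two backbones. Given the parities of the currents, the edges belong to the support independently, each with probability at least $1-1/\cosh\beta_2$. So if neither backbone is wild, the conditional probability of $o\not\leftrightarrow g$ is at most $e^{-c_1n}$. Here $c_1>0$ depends only on $G$ and $\ell$.

The term $(u,v)$ is thus at most
$$w(u)f(g^{-1}v)+f(u)w(g^{-1}v)+e^{-c_1n}f(u)f(g^{-1}v).$$
By Cauchy-Schwarz, the terms with $|u|=n$ sum to at most $C'_g(e^{(\theta-1)n}+e^{(2\theta-c_1)n})$. Each of the terms with small $|u|$ is at most 1. Take $\theta=\min\{\alpha,1/2,c_1/3\}$.
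\end{proof}

\begin{proposition}\label{gap}
We have $\beta_2<\beta_u$.
\end{proposition}

\begin{proof}
Let $M=2\sup_n\|\tau_{\beta_2}\|_{[n]}$, so that $2\leq M<\infty$. Take $\theta$ from Lemma \ref{lipschitz}. Decrease it so that $\theta\leq\alpha/2$ and $e^{2\theta}$ is smaller than the exponential growth rate of $G$. Choose an even $N$ with $(C_*M)^{3/N}\leq e^\theta$, and then $\eps>0$ with $\eps\sum_{|g|\leq N}C_g\leq M/4$. For $R<\infty$ the function
$$\Theta(\beta)=\max_ne^{-\theta n}\|\tau^R_\beta\|_{[n]}$$
is continuous and nondecreasing, and $\Theta(\beta_2)\leq M/2$.

Suppose that $\Theta(\beta)\leq M$ for some $\beta\in[\beta_2,\beta_2+\eps]$, and put $f=\tau^R_\beta$. Integrating Lemma \ref{lipschitz} gives $\|f\|_{[n]}\leq3M/4$ for $n\leq N$. For $n\leq N/2$ and $k>N$ we have $e^{-\alpha(k-n)}\|f\|_{[k]}\leq Me^{(\theta-\alpha/2)k}\leq M$. So $\bar f(n)\leq M$ for $n\leq N/2$. Every $n>N$ is a sum of at most $3n/N$ such integers, and Lemma \ref{submult} gives $\|f\|_{[n]}\leq(C_*M)^{3n/N}\leq e^{\theta n}$. We conclude that $\Theta(\beta)\leq3M/4$.

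By continuity, $\Theta(\beta_2+\eps)\leq M$. As $\eps$ does not depend on $R$, we get $\|\tau_{\beta_2+\eps}\|_{[n]}^2\leq M^2e^{2\theta n}$. The spheres grow faster than this, so $\inf\tau_{\beta_2+\eps}=0$.
\end{proof}

\section{Gradients on groups with property (T)}\label{rigid}

Let $\Gamma$ be infinite with property (T). Then there is a $\rho<1$ such that in every unitary representation, the averaging operator of the lazy walk has spectrum in $[0,\rho]\cup\{1\}$. For a factor of iid, $k$ steps of averaging multiply the variance of a local function by at most $\rho^{2k}$. This passes to weak limits, so weak limits of factors of iid are ergodic.

For a gradient that is itself a factor of iid, the next proposition follows from the superrigidity theorem of Popa and Sasyk \cite{PS,P}. An approximating sequence need not consist of gradients, so we give a version of their argument that tolerates errors.

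\begin{proposition}\label{superrigid}
Suppose that the free gradient is a weak limit of factors of iid. Then there are $m\in[-1,1]$ and $c:\Gamma\to\mathbb R$ such that $\tau(g)=|m^2+c(g)|$, and $|\sum_gf(g)c(g)|\leq\|f\|_\op$ for all finitely supported $f$.
\end{proposition}

\begin{proof}
For an invariant edge labelling $\zeta$, let $\|\zeta\|$ be the probability that a uniform edge at $o$ has label $-1$. Let $\Psi_k\zeta(v)$ be the sign of the average, over $k$-step lazy walks from $v$, of the product of the labels crossed. The sign of 0 is taken to be $1$. We first show:
\begin{equation}\label{correct}
\text{if $\zeta$ is an ergodic gradient with $\|\zeta\|<1-\rho$, then }\|\zeta\,\nabla\Psi_k\zeta\|\to0\text{ as }k\to\infty.
\end{equation}
Write $\zeta=\nabla\psi$ with a uniform global sign, so that $\psi$ is invariant. The $k$-step averages $\psi^{(k)}_v$ converge in $L^2$ to an invariant random variable $\bar\psi$. The spectral gap gives $\E(\psi_o-\bar\psi)^2\leq\|\zeta\|/(1-\rho)<1$. Since $|\bar\psi|$ is an invariant function of $\zeta$, it is a nonzero constant. Thus $\Psi_k\zeta(v)={\rm sign}(\psi_v\psi^{(k)}_v)$ tends to $\psi_v\,{\rm sign}\,\bar\psi$ in probability, which proves \eqref{correct}.

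Let the factors $\zeta_n$ converge weakly to $\nabla\sigma$. Define
$$\Phi_n(t)=\inf_s\|\zeta_n(\xi)\,\zeta_n(\xi^t)\,\nabla s\|,$$
where $s$ ranges over the $\pm1$ vertex labellings that are factors of $(\xi,\xi',U)$. Then $\Phi_n$ is continuous and $\Phi_n(0)=0$. We claim that $\Phi_n(1)\to0$. Otherwise there is an $\eps\in(0,(1-\rho)/2)$ such that $\Phi_n(t_n)=\eps$ for some $t_n$, along a subsequence. Choose $s_n$ so that $\hat\zeta_n=\zeta_n(\xi)\zeta_n(\xi^{t_n})\nabla s_n$ has $\|\hat\zeta_n\|\leq2\eps$, and pass to a weak limit $\hat\zeta$. The product of $\hat\zeta_n$ along any fixed cycle is 1 with probability tending to 1. So $\hat\zeta$ is a gradient, and it is ergodic. By \eqref{correct}, $\|\hat\zeta\,\nabla\Psi_k\hat\zeta\|<\eps$ for some $k$. As $\Psi_k$ is local, the same holds for $\hat\zeta_n$ with $n$ large. This contradicts $\Phi_n(t_n)=\eps$.

So there are factors $s_n$ with $\|\zeta_n(\xi)\zeta_n(\xi')\nabla s_n(\xi,\xi',U)\|\to0$. Using further independent labels, put
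$$r_n=s_n(\xi,\xi',U)\,s_n(\xi',\xi'',U')\,s_n(\xi'',\xi,U'').$$
Each copy of $\zeta_n$ occurs twice in the product of the three relations, so $\|\nabla r_n\|\to0$. By the spectral gap, $\Var(r_n(o))\to0$. Fixing suitable values of $\xi'',U',U''$ by Fubini's theorem, we find $\pm1$-valued functions $u_n,v_n$ such that $s_n(\xi,\xi',U)(o)=u_n(\xi)v_n(\xi')$ with probability tending to 1. Extend $u_n$ and $v_n$ equivariantly to vertex labellings. Then the labellings $\zeta_n(\xi)\nabla u_n(\xi)$ and $\zeta_n(\xi')\nabla v_n(\xi')$ agree on each edge with probability tending to 1. They are independent, so along a subsequence they converge in probability to a deterministic labelling.

Multiplying along a path from $o$ to $g$ gives $\tau(g)=\lim_n|\E u_n(o)u_n(g)|$. Along a further subsequence, put $m=\lim\E u_n(o)$ and $c(g)=\lim\Cov(u_n(o),u_n(g))$. The bound on $c$ is \eqref{spectral}.
\end{proof}

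\begin{proofof}{Theorem \ref{kazhdan}}
The inequalities $\beta_c<\beta_2<\beta_u$ are Propositions \ref{threshold} and \ref{gap}. Assume property (T). For $\beta<\beta_u$, Lemma \ref{lro} shows that the spectral measure of $\sigma_o$ has no atom at 1. Hence
\begin{equation}\label{decay}
\E\tau_\beta(Z_k)\leq\rho^k\qquad\text{for all }k.
\end{equation}
The case $k=1$ and \eqref{griffiths} give $\beta_u<\infty$. By left continuity, \eqref{decay} also holds at $\beta_u$. (This follows an argument of \cite{LS} for percolation.)

Let $\beta\leq\beta_u$, and suppose that the gradient is a weak limit of factors of iid. Apply Proposition \ref{superrigid}. Taking $f$ to be the law of $Z_k$ gives $\E\tau(Z_k)\geq m^2-\rho^k$. So $m=0$ by \eqref{decay}, and $\tau=|c|$. Taking $f$ to be the restriction of $c$ to the sphere of radius $n$, and using \eqref{haag}, gives $\|\tau\|_{[n]}\leq C(2n+1)$. By Proposition \ref{threshold}, $\beta\leq\beta_2$.

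Conversely, the gradient is a factor of iid for $\beta<\beta_2$ and for $\beta>\beta_u$ by Theorem \ref{positive}. At $\beta_2$ it is a weak limit of such factors by left continuity.
\end{proofof}

\section{Factor of iid constructions}\label{constructions}

Now $G$ is any infinite Cayley graph. For the spins we use the Gaussian observations of \cite{NSZ,O1}. We combine them with the inequality of Ding, Song and Sun \cite[Corollary 1.3]{DSS}: in any external field, the covariance of $\sigma_u$ and $\sigma_v$ is at most its value in zero field. A similar combination was used for log-Sobolev inequalities in \cite{BD}.

\begin{lemma}\label{spins}
If $T=T_\beta$ is bounded on $\ell^2$, then the free Ising measure is a factor of iid.
\end{lemma}

\begin{proof}
Let $X_v(t)=t\sigma_v+B_v(t)$, where the $B_v$ are Brownian motions, independent of each other and of $\sigma$. For a finite $\Lambda\ni o$ and $h\in\mathbb R^\Lambda$, let $m_v(h)=\E[\sigma_ve^{h\cdot\sigma}]/\E[e^{h\cdot\sigma}]$. By FKG and \cite{DSS}, $0\leq\partial m_v/\partial h_w\leq\tau(v,w)$. By Bayes' formula, $m_v(X_\Lambda(t))$ is the conditional mean of $\sigma_v$ given $X_\Lambda$ up to time $t$. So by L\'evy's characterization,
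$$W^\Lambda_v(t)=X_v(t)-\int_0^tm_v(X_\Lambda(s))\,ds,\qquad v\in\Lambda,$$
are independent Brownian motions. Write $\|\cdot\|_t$ for the supremum norm on $[0,t]$. By martingale convergence, $\|W^\Lambda_v-W_v\|_t\to0$ in $L^2$ as $\Lambda\uparrow\Gamma$, where $W_v$ is defined by conditioning on all coordinates of $X$. Hence the $W_v$ are iid, and $(\sigma,W)$ is invariant. It suffices to show that $\sigma_o=\lim X_o(t)/t$ is a function of $W$.

The displayed equation has a Lipschitz drift, so $X_o(t)=F^\Lambda(W^\Lambda)$ for a deterministic map $F^\Lambda$. Iterating the equation gives
$$|F^\Lambda(w)-F^\Lambda(w')|\leq\sum_vc_v\|w_v-w'_v\|_t,\qquad c_v=e^{tT}(o,v),$$
and $\sum_vc_v^2<\infty$. For $Q\subset\Lambda$, let $F^\Lambda_Q$ be $F^\Lambda$ with the coordinates outside $Q$ integrated out. By the Efron-Stein and Doob inequalities,
$$\E\bigl(X_o(t)-F^\Lambda_Q(W^\Lambda)\bigr)^2\leq4t\sum_{v\notin Q}c_v^2.$$
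For fixed $Q$, the Lipschitz bound gives $F^\Lambda_Q(W^\Lambda)-F^\Lambda_Q(W)\to0$ in $L^2$. Letting $\Lambda$ and then $Q$ increase to $\Gamma$, we obtain $X_o(t)$ as an $L^2$ limit of functions of $W$.
\end{proof}

\begin{lemma}\label{loops}
If $T=T_\beta$ is bounded on $\ell^2$, then the free Loop $O(1)$ model of parameter $x=\tanh\beta$ is a factor of iid.
\end{lemma}

\begin{proof}
We reveal the configuration one component at a time. For a finite $A\subset\Gamma$, let $\Prob_A$ be the model on the graph induced by $A$, with partition function $\calZ(A)$. The component $K_v$ of $v\in A$ has law
$$\nu_{A,v}(K)=x^{|E(K)|}\calZ(A\setminus K)/\calZ(A),$$
and given $K_v$ the rest has law $\Prob_{A\setminus K_v}$. Put $\nu_{A,v}=0$ if $v\notin A$. We need two estimates.

First, $\nu_{A',v}(K)\geq\nu_{A,v}(K)$ whenever $K\subset A'\subset A$. Indeed, with edge dependent parameters we have $\partial_{x_e}\log\calZ=(\E\nabla\sigma(e)-x_e)/(1-x_e^2)$. This is nonnegative and increases with the other parameters, by the Griffiths inequalities. Turning on the edges that touch $K$ one by one shows that $\calZ(A)/\calZ(A\setminus K)$ increases with $A$.

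Second,
\begin{equation}\label{threepoint}
\Prob_A(w\in K_v)\leq\tau(v,w)^2,\qquad\Prob_A(w,z\in K_v)\leq2\tau(v,w)\tau(w,z)\tau(z,v).
\end{equation}
The model is the odd part of a sourceless current, so it suffices to prove these bounds under $\Prob^{\emptyset,\emptyset}$, where the first is \eqref{switch}. For the second (compare \cite[Appendix A]{AD}), let $Y$ be the correlation of $\sigma_v$ and $\sigma_w$ in the complement of the cluster of $z$, with $Y=0$ if that cluster contains $v$ or $w$. By \eqref{switch},
$$\Prob^{\emptyset,\emptyset}(v\leftrightarrow w,\ v\not\leftrightarrow z)=\E Y^2\geq(\E Y)^2=\bigl(\tau_A(v,w)-\tau_A(v,z)\tau_A(z,w)\bigr)^2.$$
Subtract this from $\tau_A(v,w)^2$.

Let $A'=A\setminus\{u\}$ with $u\in A$, and let $u\notin K$. Conditioning on $K_u$ and using the first estimate gives $\nu_{A,v}(K)\geq\nu_{A',v}(K)\Prob_A(K_u\cap K=\emptyset)$. Therefore
$$0\leq\nu_{A',v}(K)-\nu_{A,v}(K)\leq\nu_{A',v}(K)\sum_{z\in K}\tau(z,u)^2.$$
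Components containing $u$ are controlled directly by \eqref{threepoint}. Changing one vertex at a time, for all finite $A,A'$ we obtain
\begin{equation}\label{influence}
\sum_{K\ni w}|\nu_{A,v}(K)-\nu_{A',v}(K)|\leq\sum_{u\in A\triangle A'}D(v,w,u),
\end{equation}
where $D(v,w,u)=4\sum_z\tau(v,w)\tau(w,z)\tau(z,v)\tau(z,u)^2$.

Give every vertex $v$ a Poisson clock of rate 1. Attach to each ring an independent Poisson process of unit intensity of triples $(K,r,s)$, where $K\ni v$ is a finite subgraph, $r\in[0,1]$ and $s\geq0$. For a finite $\Lambda$, start with $A=\Lambda$. When some $v\in A$ rings, take the triple with the smallest $s$ among those with $r\leq\nu_{A,v}(K)$. Declare its $K$ to be a component, and remove it from $A$. The final configuration has law $\Prob_\Lambda$.

Run this for $\Lambda\subset\Lambda'$ with the same randomness, and let $A,A'$ be the current sets. Suppose that $v\in A\cap A'$ rings. The first triple accepted by either process has type $K$ and is rejected by the other with probability at most $|\nu_{A,v}(K)-\nu_{A',v}(K)|$. In that case the other process takes a fresh sample. So the probability that the two choices differ and one of them contains $w$ is at most
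$$\sum_{u\in A\triangle A'}\bigl(D(v,w,u)+D(v,v,u)\tau(v,w)^2\bigr).$$
By \eqref{influence} this bound also holds for $v\in A\triangle A'$. Let $J(w,u)$ be the sum over $v$ of the expression in parentheses. The row sums of $J$ are bounded, because $T^2(o,o)$ and $T^3(o,o)$ are finite. Let $p_t(w)$ be the probability that the two processes have disagreed at $w$ by time $t$, either about its membership in the current set or about its component. Then
$$p_t\leq1_{\Gamma\setminus\Lambda}+\int_0^tJp_s\,ds,\qquad\text{and so}\qquad p_t(w)\leq\sum_{u\notin\Lambda}e^{tJ}(w,u).$$
This tends to 0 as $\Lambda\uparrow\Gamma$, uniformly in $\Lambda'$. The component of $w$ is still undeclared at time $t$ with probability at most $e^{-t}$. Hence the final configurations converge in probability to a limit that does not depend on the exhaustion. The limit is therefore equivariant, and it has the free Loop $O(1)$ law.
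\end{proof}

\begin{proofof}{Theorem \ref{positive}}
For $\beta<\beta_2$ use Lemmas \ref{spins} and \ref{loops}. Let $\beta>\beta_u$, and generate $\omega$ with law $\phi$ as a factor of iid. By Lemma \ref{lro} it has one infinite cluster. Give this cluster spin $+1$, and give the finite clusters independent fair signs. A global flip does not change the gradient, so the result has the required gradient.

By uniqueness and deletion tolerance, the infinite cluster has one end. Every finite cut in it therefore has a finite side, so its free and wired uniform even subgraphs coincide. The wired one is a factor of iid on any unimodular random graph of finite expected degree that is not two-ended \cite[Theorem 1.1]{ARS}. On the finite clusters a uniform even subgraph can be sampled directly. Together these give the free uniform even subgraph of $\omega$, which has the free Loop $O(1)$ law (see \cite{ARS} or \cite[Theorem 5]{T}).
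\end{proofof}

\end{document}
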